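\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{Def}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}^3}
\newcommand{\p}{\partial}
\newcommand{\nb}{\nabla}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}

\title[CMC foliations in quasi-Fuchsian manifolds]{Constant mean curvature foliations outside a universal neighborhood of the convex core}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53A10, 57K32}

\begin{abstract}
We prove that every quasi-Fuchsian manifold has a foliation by closed surfaces of constant mean curvature which covers all points at distance more than $1.82$ from the convex core. For $1.9\le |H|<2$, the leaf of mean curvature $H$ is the only closed connected embedded surface with this mean curvature that separates the two ends. These constants depend neither on the manifold nor on the genus. We also show that, for $|H|$ in a universal interval $(H_1,2)$, the asymptotic Plateau problem in $\HH$ has exactly one solution for every Jordan curve. The main step is a sign for the third variation at a degenerate stable surface, valid in all hyperbolic $3$-manifolds.
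\end{abstract}

\maketitle

%------------------------------------------------------
\section{Introduction}

\subsection{The setting}
Let $\Sigma$ be a closed oriented surface of genus at least two. Throughout, the mean curvature $H$ is the sum of the principal curvatures, so horospheres have $H=2$.

A Fuchsian manifold $(\Sigma\times\R,\ \cosh^2(r)g_0+dr^2)$ is foliated by surfaces of constant mean curvature (CMC) $2\tanh r$. Huang, Lin and Zhang \cite{HLZ20} used these leaves as barriers for the mean curvature flow, as the first step of a program to find canonical surfaces in hyperbolic $3$-manifolds by flows. In a general quasi-Fuchsian manifold, both the barriers and the target of such a flow are in question. There can be many closed incompressible minimal surfaces (\cite{And83,HW15}), and a global CMC foliation need not exist (\cite{HW13}). A conjecture attributed to Thurston predicts such a foliation when the manifold is almost Fuchsian, that is, when it contains a closed minimal surface with principal curvatures in $(-1,1)$.

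The known positive results are of two kinds. Mazzeo and Pacard \cite{MP11} foliated some neighborhood of infinity in each end. Quinn \cite{Qui20} gave another proof, and Choudhury, Mazzoli and Seppi \cite{CMS23} showed that the range of $H$ obtained in this way is locally uniform in the manifold. Secondly, global foliations exist near the Fuchsian locus (\cite{CMS23}), and when the minimal surface has $C^1$-small second fundamental form (\cite{HLZ23}). These results do not tell how far from the convex core the foliation of a general quasi-Fuchsian manifold begins.

The situation is similar for the asymptotic Plateau problem in $\HH$. Solutions exist for $|H|<2$ (see \cite{Ton96}). Uniqueness has been obtained for special curves, such as star-shaped ones (\cite{GS00}), and generically among minimizers (\cite{Cos06}). For $H=0$, a quasicircle can bound uncountably many stable disks (\cite{HLS23}).

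We will show that non-uniqueness disappears, for all manifolds and all curves at once, when $|H|$ exceeds a universal constant less than $2$. Our tool is the flow through CMC surfaces, with $h=H/2$ as time:
\begin{equation}\label{flow}
\frac{\p F}{\p h}=f\nu,\qquad Lf=2,\qquad L=-\Delta+2-|A|^2 .
\end{equation}
Here $\nu$ is the unit normal and $A$ is the second fundamental form. A two-sided CMC surface is \emph{stable} if $L\ge0$ on all compactly supported functions, with no volume constraint. A closed one is \emph{strictly stable} if the first eigenvalue of $L$ is positive.

\subsection{Main results}
Put
\[
H_0=\frac{6}{\sqrt{10}}=1.897\ldots,\qquad r_0=\tanh^{-1}(H_0/2)=\sinh^{-1}(3)=1.818\ldots
\]

\begin{theorem}\label{main}
Let $M\cong\Sigma\times\R$ be a quasi-Fuchsian manifold and let $H_0<|H|<2$. Then there is exactly one closed connected embedded surface $S_H\subset M$ which separates the two ends and has constant mean curvature $H$ with respect to the normal pointing to the positive end. It is strictly stable and isotopic to $\Sigma\times\{0\}$.

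The surfaces $S_H$ are the leaves of a smooth foliation of an open subset of $M$. This subset contains every point at distance more than $r_0$ from the convex core.
\end{theorem}

No assumption on genus, incompressibility or stability is made in the uniqueness statement. With a larger constant, the group can be dispensed with.

\begin{theorem}\label{jordan}
There is a universal constant $H_1<2$ with the following property. Let $\Lambda\subset\p_\infty\HH$ be any Jordan curve, with complementary domains $\Omega^\pm$, and let $H_1<|H|<2$. Then there is exactly one connected properly embedded surface with asymptotic boundary $\Lambda$ which separates $\Omega^-$ from $\Omega^+$ and has constant mean curvature $H$ with respect to the normal pointing to $\Omega^+$. It is a stable disk and it bounds a convex set.
\end{theorem}

Uhlenbeck \cite{Uhl83} parametrized almost Fuchsian manifolds by the conformal class and the Hopf differential of their minimal surface. The surfaces $S_H$ do this for all quasi-Fuchsian manifolds.

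\begin{cor}\label{param}
Fix $H\in(H_0,2)$. The conformal class and the Hopf differential of $S_H$ define a mapping class group equivariant homeomorphism from the quasi-Fuchsian space of $\Sigma$ onto an open subset of the cotangent bundle of Teichm\"uller space.
\end{cor}

The proof also gives an obstruction in closed manifolds.

\begin{cor}\label{fiber}
In a closed hyperbolic $3$-manifold which fibers over the circle with fiber $\Sigma$, every smooth embedded surface isotopic to the fiber has a point where $|H|\le 7/4$.
\end{cor}

\begin{remark}
We do not settle Thurston's conjecture, since Theorem \ref{main} says nothing about $|H|\le H_0$. We do not expect $H_0$ to be optimal, and we have not computed $H_1$. Proposition \ref{lower} shows that necessarily $H_1>1.3$.
\end{remark}

\subsection{Interaction between geometry and analysis}
The flow \eqref{flow} can stop where $L$ acquires a kernel. The usual way to prevent this is to keep $|A|^2<2$, and this is what ties earlier arguments to almost umbilic surfaces. We make no attempt to do so. Instead we examine a hypothetical degenerate leaf. The CMC surfaces near it form a curve, and we prove that for $H\ge H_0$ the mean curvature has a nondegenerate \emph{minimum} along this curve. A stable branch can therefore begin at such a surface, but it can never end at one. So the number of stable solutions is nondecreasing in $H$. It is always at least one, and it equals one for $H$ close to $2$. Hence it is identically one.

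The sign comes from an explicit inequality which couples the curvature of a stable surface to the gradient of a positive Jacobi field (Theorem \ref{gradient}). We prove it by the method of Cheng and Yau \cite{CY75}. The local analysis at a turning point is in the spirit of Crandall and Rabinowitz \cite{CR75}. Hyperbolic geometry enters twice more: horospherical convexity keeps the leaves embedded, and Nehari's bound for univalent functions gives uniqueness for $H$ close to $2$. In the last step we use Epstein's description of surfaces by metrics at infinity \cite{Eps84}, which was applied to CMC surfaces in \cite{Qui20,CMS23}.

\subsection{Outline of the paper}
Notation, quoted results and evolution equations are collected in \S\ref{prelim}. Theorem \ref{main} and the two corollaries are proved in \S\ref{proof}. In \S\ref{general} we turn to arbitrary Jordan curves, where we prove Theorem \ref{jordan} and the lower bound for $H_1$. The third variation is computed in the Appendix.

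%------------------------------------------------------
\section{Preliminaries}\label{prelim}

\subsection{Quasi-Fuchsian manifolds}
A quasi-Fuchsian manifold is a quotient $M=\HH/\Gamma\cong\Sigma\times\R$ whose limit set is a Jordan curve $\Lambda$. Its convex core, the quotient of the convex hull of $\Lambda$, is compact. The two complementary domains $\Omega^\pm$ of $\Lambda$ correspond to the two ends. Exchanging the ends changes the sign of $H$, so we will mostly take $H>0$.

A \emph{region} is a closed connected subset which is a three-dimensional submanifold with smooth boundary. Its boundary is always oriented by the outward normal.

\begin{Def}
A region in a complete hyperbolic manifold $M\cong\Sigma\times\R$ is \emph{admissible} if, for some $T$, it contains $\Sigma\times(-\infty,-T]$ and misses $\Sigma\times[T,\infty)$. A region in $\HH$ is \emph{admissible} for a Jordan curve $\Lambda$ if it contains a neighborhood of each point of $\Omega^-$ and misses a neighborhood of each point of $\Omega^+$.

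In both cases, an \emph{$h$-region} is an admissible region whose boundary has constant mean curvature $2h$. It is \emph{stable} if its boundary is.
\end{Def}

An admissible region in a quasi-Fuchsian manifold carries the fundamental group. Its preimage in $\HH$ is thus connected, and is admissible for the limit set.

Our barriers are the following. For $0<k<1$ and any $\Lambda$, there is a convex admissible region whose boundary has product of principal curvatures equal to $k$ (\cite{RS94}). Its mean curvature is at least $2\sqrt k$. Each component of the complement of the convex core of a quasi-Fuchsian manifold is foliated by closed convex surfaces of this kind, which leave every compact set as $k\to1$ (\cite{Lab91}).

\subsection{Surfaces of constant mean curvature}\label{cmc}
Let $S$ be a two-sided surface in a hyperbolic $3$-manifold, with induced metric $g$, shape operator $B=\bar\nb\nu$ and $A=g(B\cdot,\cdot)$. Suppose that $H=2h$ is constant, with $|h|<1$. Write $A=hg+A_0$, let $h\pm\mu$ with $\mu\ge0$ be the principal curvatures, and put
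\[
\sigma=\sqrt{1-h^2},\qquad m=\mu/\sigma .
\]
The Gauss curvature and the Jacobi operator are
\begin{equation}\label{gauss}
K=-\sigma^2(1+m^2),\qquad L=-\Delta+2\sigma^2(1-m^2).
\end{equation}
By the Codazzi equation, $\Div A_0=0$ and $A_0$ is the real part of a holomorphic quadratic differential, the Hopf differential. In particular,
\begin{equation}\label{simons}
\Delta\log m=2K\qquad\text{where } m>0 .
\end{equation}
We will use four known facts.

\smallskip
(a) A complete noncompact $S$ is stable if and only if it has a positive solution of $Lf=0$, and covers of stable surfaces are stable (\cite{FS80}). A complete stable $S$ has bounded second fundamental form (\cite{RST10}).

\smallskip
(b) If $S$ is simply connected, then $\sigma^2g$ and $\sigma A_0$ are the fundamental forms of a minimal immersion in $\HH$ with principal curvatures $\pm m$ (\cite{Law70}). If $S$ is complete, elliptic estimates therefore bound all covariant derivatives of $\sigma A_0$ in the metric $\sigma^2g$ in terms of $\sup m$ alone.

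\smallskip
(c) Let $S\subset\HH$ have $B>-1$. The Gauss map $G$, which sends a point to the endpoint of its normal ray, is a conformal local diffeomorphism for the metric $g^*=g((1+B)\cdot,(1+B)\cdot)$. This metric has curvature $K/\det(1+B)$. If $g^*=G^*(e^{2\phi}|dz|^2)$ locally, where $z$ is an affine coordinate on $\p_\infty\HH$, then
\begin{equation}\label{epstein}
\frac{\mu}{\det(1+B)}=2e^{-2\phi}\,|\phi_{zz}-\phi_z^2| .
\end{equation}
See \cite{Eps84,KS08}.

\smallskip
(d) Let $E$ be a set of locally finite perimeter which minimizes $\Per-2h\Vol$ under compactly supported changes in an open set $O$. Then $\p E\cap O$ is a smooth properly embedded stable surface of mean curvature $2h$. The same holds under a constraint $E\subset V$ if $V$ is a region with $H>2h$ on $\p V$, and under a constraint $E\supset V$ if $H<2h$ on $\p V$. In both cases $\p E\cap O$ misses $\p V$, by the maximum principle. Locally $L^1$ limits of minimizers are minimizers. See \cite{Mag12,Mor03} for the compactness and regularity theory.

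\subsection{Evolution equations}
\begin{pro}\label{third}
Let $S_s$ be a smooth family of closed immersed surfaces in a hyperbolic $3$-manifold, with constant mean curvatures $2h(s)\in(-2,2)$ and normal speed $f$. Then
\begin{equation}\label{first}
Lf=2h'(s).
\end{equation}
If $h'(0)=0$, then at $s=0$ we have
\begin{equation}\label{cubic}
h''\int_S f=\int_S 2h(\sigma^2+\mu^2)f^3-3f\,A_0(\nb f,\nb f).
\end{equation}
\end{pro}

The proof is given in the Appendix.

%------------------------------------------------------
\section{Proof of Main Theorem}\label{proof}
In \S\ref{squeeze} we produce stable solutions between barriers. The curvature estimate of \S\ref{estimate} is used in \S\ref{stability} to describe the stable solutions locally, and in \S\ref{embedded} to prove that they are compact. In \S\ref{infinity} we obtain uniqueness for $H$ near $2$. The solutions are counted in \S\ref{count}.

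\subsection{The squeeze}\label{squeeze}
\begin{lem}\label{height}
Let $0<h<1$. The boundary of an $h$-region in $\HH$ lies within distance $\tanh^{-1}h$ of the convex hull of $\Lambda$. Hence, in a quasi-Fuchsian manifold, it lies within this distance of the convex core.
\end{lem}

\begin{proof}
Let $S$ be the boundary, and let $D$ be a closed half-space whose ideal boundary misses $\Lambda$. Then $S\cap D$ is compact. Suppose that the maximum $r$ of $\dist(\cdot,\p D)$ on $S\cap D$ is positive. Then $S$ touches an equidistant surface of mean curvature $2\tanh r$ from its convex side, so $\tanh r\le h$. The lemma follows by varying $D$.
\end{proof}

\begin{lem}\label{exist}
Let $M\cong\Sigma\times\R$ be a complete hyperbolic manifold. Let $V_-\subset\operatorname{int}V_+$ be admissible regions with $H<2h$ on $\p V_-$ and $H>2h$ on $\p V_+$. Then there is a stable $h$-region $W$ with $V_-\subset\operatorname{int}W$ and $W\subset\operatorname{int}V_+$.
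\end{lem}

\begin{proof}
The set $V_+\setminus V_-$ is relatively compact. Minimize $\Per(E)-2h\Vol(E\setminus V_-)$ over $V_-\subset E\subset V_+$, apply (d), and take the component of the minimizer which contains $V_-$.
\end{proof}

In a quasi-Fuchsian manifold, a convex surface far out in the negative end bounds an admissible region with $H<0$. The convex surfaces far out in the positive end have $H>2h$, for any given $h<1$. So \emph{stable $h$-regions exist for all $h\in(0,1)$}.

\subsection{The curvature estimate}\label{estimate}
A bound $m\le C$ for complete stable surfaces follows from \cite{RST10} and (b). We need an explicit bound which also sees the Jacobi field.

\begin{theorem}\label{gradient}
Let $S$ be a complete two-sided immersed surface of constant mean curvature $2h\in(-2,2)$ in a hyperbolic $3$-manifold. If $f>0$ and $Lf=0$, then
\begin{equation}\label{P}
3|\nb\log f|^2+2\mu^2\le30\,\sigma^2 .
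\end{equation}
In particular, every complete stable surface satisfies $\mu^2\le15(1-h^2)$.
\end{theorem}

\begin{proof}
The second statement follows from the first one on the universal cover, by (a). To prove \eqref{P}, pass to the universal cover and use the metric $\sigma^2g$ for the rest of the proof. Put
\[
w=\log f,\qquad X=|\nb w|^2,\qquad Y=m^2,\qquad P=X+\tfrac23Y .
\]
We must show that $P\le10$. By \eqref{gauss} and \eqref{simons}, the curvature is $-1-Y$, and
\begin{equation}\label{system}
\Delta w=D:=2-2Y-X,\qquad \Delta Y=\frac{|\nb Y|^2}{Y}-4Y(1+Y),
\end{equation}
the second equation holding where $Y>0$.

By (a) and (b), $S$ is a Cartan--Hadamard surface on which $Y$ and all its derivatives are bounded. The Harnack inequality and Schauder estimates then bound all derivatives of $w$ of positive order. Take base points along which $P$ tends to its supremum, subtract constants from $w$, and pass to a pointed smooth limit. We may thus assume that $P$ attains its maximum.

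Suppose that this maximum exceeds $10$. We compute at a maximum point. Choose an orthonormal frame with $\nb w=\sqrt X\,e_1$, and let $y=\nb^2w(e_1,e_1)$. Then
\[
e_1(X)=2\sqrt X\,y,\qquad \nb Y=-\tfrac32\nb X .
\]
Bochner's formula gives
\begin{align}
\tfrac12\Delta X&=|\nb^2w|^2-\langle\nb w,2\nb Y+\nb X\rangle-(1+Y)X\notag\\
&\ge y^2+(D-y)^2+4Xy-(1+Y)X.\label{bochner}
\end{align}

If $Y=0$ at this point, then $\nb Y=0$, $\Delta Y\ge0$, $X=P$ and $y=0$. Hence $0\ge\frac12\Delta P\ge(P-1)(P-4)$, which is false.

If $Y>0$, we use $|\nb Y|^2\ge9Xy^2$ in \eqref{system} and add \eqref{bochner}:
\begin{align*}
0\ge\tfrac12\Delta P&\ge y^2+(D-y)^2+4Xy+\frac{3X}{Y}y^2-(1+Y)\bigl(X+\tfrac43Y\bigr)\\
&=\frac{3P}{Y}\,y^2+2(3P-2)y+D^2-(1+Y)\bigl(P+\tfrac23Y\bigr).
\end{align*}
Minimize the last expression over $y$ and substitute $D=2-P-\frac43Y$. The result is
\[
0\ge\frac{10}{9}Y^2-\Bigl(\frac43P+2+\frac4{3P}\Bigr)Y+(P-1)(P-4).
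\]
Since $P>10$, the right side is at least
\[
\frac{10}{9}Y^2-\frac{116}{75}PY+\frac{27}{50}P^2 .
\]
This quadratic form is positive definite, because $(116/75)^2<12/5$. We have again reached a contradiction.
\end{proof}

For a complete stable surface, the smaller principal curvature $h-\mu$ therefore satisfies
\begin{equation}\label{convex}
h-\mu>-1\quad\text{if }h>\tfrac78,\qquad\quad h-\mu>0\quad\text{if }h>\tfrac{\sqrt{15}}4 .
\end{equation}

\subsection{Preserving stability}\label{stability}
Let $h_0=H_0/2=3/\sqrt{10}$. For $h\in(0,1)$, the condition $h\ge h_0$ is equivalent to $h\ge3\sigma$. Note that $h_0>7/8$.

\begin{theorem}\label{turn}
Let $S$ be a closed connected stable surface of constant mean curvature $2h$ in a hyperbolic $3$-manifold, with $h_0\le h<1$. The CMC surfaces which are $C^{2,\alpha}$-small normal graphs over $S$ form a smooth curve $S_s$, $|s|<\epsilon$, with $S_0=S$ and with positive normal speed. Let $2h(s)$ be their mean curvatures.
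\begin{enumerate}
\item If $S$ is strictly stable, then $h'(s)>0$ and every $S_s$ is strictly stable.
\item Otherwise $h'(0)=0$ and $h''(0)>0$. In this case $S_s$ is strictly stable for $s>0$ and unstable for $s<0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\mathcal H(u)$ be the mean curvature of the normal graph of $u$. The map $(u,a)\mapsto\mathcal H(u)-2a$, from $C^{2,\alpha}\times\R$ to $C^{\alpha}$, has derivative $(v,b)\mapsto Lv-2b$ at $(0,h)$.

If $S$ is strictly stable, then $L$ is invertible and $L^{-1}1>0$. The implicit function theorem gives (1).

Otherwise the kernel of $L$ is spanned by a function $f>0$, and the range $f^\perp$ of $L$ does not contain $1$. So the derivative is onto, and its kernel is spanned by $(f,0)$. We again obtain a smooth curve, whose normal speed at $s=0$ is $f$, and $h'(0)=0$.

Put $X=\sigma^{-2}|\nb\log f|^2$. Multiplying $Lf=0$ by $f^2$ and integrating, we find
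\begin{equation}\label{balance}
\int_S m^2f^3=\int_S(X+1)f^3 .
\end{equation}
We have $|A_0(\nb f,\nb f)|\le\sigma^3mXf^2$ and $3\sigma\le h$. Hence \eqref{cubic} and \eqref{balance} yield
\[
h''(0)\int_Sf\ \ge\ h\sigma^2\int_S\bigl(2+2m^2-mX\bigr)f^3\ =\ h\sigma^2\int_S\bigl(4-(m-2)X\bigr)f^3 .
\]
The last integrand is positive where $m\le2$. Where $m>2$, Theorem \ref{gradient} gives
\[
4-(m-2)X\ \ge\ 4-(m-2)\bigl(10-\tfrac23m^2\bigr)=\tfrac23(m-3)^2(m+4)\ \ge\ 0 .
\]
The integrand is positive at a maximum point of $f$. Therefore $h''(0)>0$.

Finally, integrate \eqref{first} against a positive first eigenfunction of $L$ on $S_s$. Since the normal speed is positive, the first eigenvalue has the sign of $h'(s)$, which is the sign of $s$.
\end{proof}

\subsection{Preserving embeddedness}\label{embedded}
An expanding CMC surface could run into itself. The first inequality in \eqref{convex} rules this out, through the following elementary lemma. We refer to \cite{BEQ15} for the general theory of horospherically convex hypersurfaces.

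\begin{lem}\label{exterior}
Let $W\subset\HH$ be a region with nonempty boundary, on which $B>-1$. Then the outward normal exponential map is a diffeomorphism from $\p W\times(0,\infty)$ onto $\HH\setminus W$.
\end{lem}

\begin{proof}
The map is a local diffeomorphism into $\HH$, since $\cosh r+\sinh r\,B>0$. For $x\notin W$, call $p\in\p W$ a \emph{foot} of $x$ if the outward normal ray from $p$ passes through $x$. A nearest point is a foot. We claim that there is no other.

Let $\rho=\dist(x,\cdot)$, a smooth proper function on $W$. At a foot, $\rho$ increases in the inward direction, and its Hessian along $\p W$ is $\coth\rho+B>0$. So the feet form a closed discrete set of strict local minima of $\rho|_W$. At any other boundary point, the vector $-\nu-\bar\nb\rho$ points into $W$ and decreases $\rho$. There are no interior critical points.

Suppose that $p\ne q$ are feet. Let $c$ be the infimum of $\max\rho$ over paths in $W$ from $p$ to $q$, so that $c>\rho(p),\rho(q)$. The compact level set $\{\rho=c\}$ contains finitely many feet. Each has a small neighborhood in $W$, missing $p$ and $q$, on whose frontier $\rho$ is strictly greater than $c$. Nearly optimal paths avoid these neighborhoods. Near the rest of the level set, a partition of unity gives a vector field which points into $W$ and strictly decreases $\rho$. Its flow pushes a nearly optimal path below the level $c$. This contradiction proves the claim.

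It remains to see that a normal ray never returns to $W$. Before a first return, the initial point of the ray is the only foot, hence the nearest point of $W$. So the distance to $W$ increases along the ray, and a return is impossible.
\end{proof}

\begin{lem}\label{product}
Let $M\cong\Sigma\times\R$ be a complete hyperbolic manifold, and let $W\subset M$ be a stable $h$-region with $7/8<h<1$. Then the normal exponential map identifies $\p W\times(0,\infty)$ with $M\setminus W$. The surface $\p W$ is connected and isotopic to $\Sigma\times\{0\}$.
\end{lem}

\begin{proof}
By \eqref{convex}, Lemma \ref{exterior} applies to the preimage of $W$ in $\HH$, which is connected. This gives the first statement. Only one component of $M\setminus W$ is unbounded, so $\p W$ is connected. The sets $\p W\times[r,\infty)$ and $\Sigma\times[T,\infty)$ form two cofinal systems of product neighborhoods of the positive end. Hence $\p W\hookrightarrow M$ is a homotopy equivalence, and such an embedded surface is isotopic to $\Sigma\times\{0\}$.
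\end{proof}

\begin{lem}\label{compact}
Let $W_n$ be stable $h_n$-regions in a quasi-Fuchsian manifold, with $h_n\to h\in(7/8,1)$. Then a subsequence of the surfaces $\p W_n$ converges smoothly, with multiplicity one, to the boundary of a stable $h$-region.
\end{lem}

\begin{proof}
The surfaces lie in a fixed compact set by Lemma \ref{height}, and they have bounded curvature by Theorem \ref{gradient}. By Lemma \ref{product}, \eqref{gauss} and the Gauss--Bonnet theorem, their areas are at most $2\pi|\chi(\Sigma)|/(1-h_n^2)$. After reparametrization, a subsequence converges smoothly to a stable immersion of $\Sigma$ with mean curvature $2h$. It suffices to show that this immersion is injective.

Its outward normal exponential map on $\Sigma\times(0,\infty)$ is a local diffeomorphism by \eqref{convex}. Being a smooth limit of injective maps, it is injective. At a double point, the two sheets are limits of disjoint sheets, so they are tangent graphs $u_1\ge u_2$ over a common plane. Their normals at the point are opposite, because the normal rays are distinct. If the normal of the upper sheet points upward, then the mean curvatures of the upper and lower sheets with respect to the upward normal are $2h$ and $-2h$. The comparison principle gives $2h\le-2h$, which is false. If it points downward, the outward collars of the two sheets overlap unless $u_1\equiv u_2$ near the point. This is also impossible, since $h\neq0$.
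\end{proof}

\subsection{Uniqueness near infinity}\label{infinity}
In this subsection $\Lambda$ is an arbitrary Jordan curve, and all regions are admissible for $\Lambda$. The letter $C$ denotes universal constants.

\begin{lem}\label{nehari}
Let $W\subset\HH$ be a stable $h$-region with $\sqrt{15}/4<h<1$. Then $W$ is convex, $\p W$ is a disk, and $\mu\le C\sigma^2$.
\end{lem}

\begin{proof}
By \eqref{convex}, $W$ is locally convex. It is closed and connected, so it is convex. Its ideal boundary is $\overline{\Omega^-}$, and therefore the Gauss map is a diffeomorphism from $\p W$ onto $\Omega^+$. We use it to identify the two.

We have $0<B<2$, so $g\le g^*\le9g$ and $1\le\det(1+B)\le4$. By (c), the complete conformal metric $\sigma^2g^*$ on $\Omega^+$ has curvature
\[
\kappa=-\frac{1+m^2}{(1+h)^2-\sigma^2m^2}\in\bigl[-16,-\tfrac14\bigr].
\]
By (b) and the bound $m^2\le15$, the gradient of $\kappa$ in this metric is at most $C$.

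Fix $p\in\Omega^+$. Let $\Phi$ be a Riemann map from the unit disk onto $\Omega^+$ with $\Phi(0)=p$, and write $\Phi^*(\sigma^2g^*)=e^{2v}|d\zeta|^2$. By the Ahlfors--Yau Schwarz lemma (\cite{Yau73}), this metric lies between $1/16$ and $4$ times the Poincar\'e metric. So $v$ and the Euclidean gradient of $\kappa$ are bounded by $C$ on $\{|\zeta|\le1/2\}$. Elliptic estimates for $\Delta v=-\kappa e^{2v}$ now give $|v_{\zeta\zeta}-v_\zeta^2|\le C$ at the origin.

With $\phi$ as in \eqref{epstein}, we have $v=\phi\circ\Phi+\log|\Phi'|+\log\sigma$. Hence
\[
v_{\zeta\zeta}-v_\zeta^2=(\phi_{zz}-\phi_z^2)\,\Phi'^2+\tfrac12\mathcal S\Phi ,
\]
where $\mathcal S\Phi$ is the Schwarzian derivative. Since $\Phi$ is univalent, $|\mathcal S\Phi(0)|\le6$ (\cite{Neh49}). Thus \eqref{epstein} gives
\[
\mu(p)\le8\sigma^2e^{-2v(0)}\bigl|v_{\zeta\zeta}-v_\zeta^2-\tfrac12\mathcal S\Phi\bigr|(0)\le C\sigma^2 .\qedhere
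\]
\end{proof}

Fix a universal $h_1\in(\sqrt{15}/4,1)$ such that Lemma \ref{nehari} gives $\mu\le\sigma/2$ whenever $h>h_1$.

\begin{lem}\label{compare}
Let $W\subset\HH$ be a stable $h$-region with $h_1<h<1$, and let $W'$ be any $h'$-region with $0<h'<1$. Then $R=\sup_{W'}\dist(\cdot,W)$ is finite, and
\[
\tfrac3{16}(1-h^2)\tanh R\le\max\{h'-h,0\}.
\]
In particular, there is at most one stable $h$-region for each $h\in(h_1,1)$.
\end{lem}

\begin{proof}
Let $r=\dist(\cdot,W)$. It is smooth outside $W$, and its level surfaces have principal curvatures $(h\pm\mu+\tau)/(1+(h\pm\mu)\tau)$, where $\tau=\tanh r$. Their mean curvature $H_r$ therefore satisfies
\begin{equation}\label{parallel}
\frac{H_r}2-h=\frac{\tau(\sigma^2-\mu^2)+h\tau^2(\sigma^2+\mu^2)}{1+2h\tau+(h^2-\mu^2)\tau^2}\ge\frac3{16}\sigma^2\tau .
\end{equation}
The convex set $W$ contains the convex hull of $\Lambda$. So $R'=\sup_{\p W'}r$ is finite by Lemma \ref{height}. The connected set $\{r>R'\}$ misses $\p W'$ and accumulates on $\Omega^+$, so it misses $W'$. Hence $R=R'$.

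Suppose that $R>0$. Fix $o\in\HH$ and let $b=\log\cosh\dist(o,\cdot)$, a proper function with bounded gradient and Hessian. For $\epsilon>0$, the function $r-\epsilon b$ attains its maximum over $\p W'$ at a point $x_\epsilon$, and $r(x_\epsilon)\to R$ as $\epsilon\to0$. At $x_\epsilon$, the surface $\p W'$ touches a level surface of $r-\epsilon b$ from the inner side. Hence $2h'\ge H_r(x_\epsilon)-O(\epsilon)$. Now apply \eqref{parallel} and let $\epsilon\to0$.
\end{proof}

\subsection{Long-time existence and uniqueness}\label{count}
We can now count the solutions.

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Stable solutions.} For $h\in[h_0,1)$, let $n(h)$ be the number of stable $h$-regions in $M$, and let $n^+(h)$ be the number of strictly stable ones. Their boundaries are connected by Lemma \ref{product}, so Theorem \ref{turn} applies to each. Together with Lemma \ref{compact}, it shows that $n(h)$ is finite and that, for $h'\in[h_0,1)$ close to $h$,
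\begin{equation}\label{number}
n(h')=n(h)\quad\text{if }h'>h,\qquad n(h')=n^+(h)\le n(h)\quad\text{if }h'<h .
\end{equation}
Hence $n$ is nondecreasing. We saw in \S\ref{squeeze} that $n\ge1$. Lifting to $\HH$ and using Lemma \ref{compare}, we get $n(h)\le1$ for $h>h_1$. Therefore $n\equiv1$. Let $W_h$ be the stable $h$-region. By \eqref{number}, it is strictly stable for $h>h_0$. Its boundary is isotopic to $\Sigma\times\{0\}$ by Lemma \ref{product}.

\smallskip
\emph{The foliation.} By Theorem \ref{turn}(1), the surfaces $\p W_h$, $h_0<h<1$, form a smooth family with positive normal speed $f$, and they solve \eqref{flow}. So the regions are strictly nested, and their boundaries smoothly foliate an open set. At a minimum point of $f$ on $\p W_h$ we have $2=Lf\le2\sigma^2f$. Thus $f\ge1/(1-h^2)$, and
\[
\dist(\p W_h,\p W_{h'})\ge|\tanh^{-1}h'-\tanh^{-1}h| .
\]
It follows that the $W_h$ exhaust $M$ as $h\to1$. By Lemma \ref{height}, a point of the positive end at distance more than $r_0$ from the convex core lies outside $W_h$ for $h$ close to $h_0$. So it lies on a leaf.

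\smallskip
\emph{Arbitrary solutions.} Let $h_0<h<1$. A closed connected embedded surface which separates the ends and has mean curvature $2h$ bounds an $h$-region $W$. Take $h_0<h'<h<h''<1$. Lemma \ref{exist} with $V_+=W$ gives a stable $h'$-region inside $W$. The same lemma with $V_-=W$ gives a stable $h''$-region containing $W$. In each case the second barrier is a convex surface far out in an end. Since $n\equiv1$,
\[
W_{h'}\subset W\subset W_{h''}.
\]
Letting $h',h''\to h$, we conclude that $W=W_h$. Put $S_{2h}=\p W_h$.

Exchanging the two ends gives $S_H$ for $-2<H<-H_0$. Such a surface bounds an admissible region which can serve as $V_-$ in Lemma \ref{exist}. It therefore lies in the interior of every $W_h$, and the two families of leaves are disjoint.
\end{proof}

\begin{proof}[Proof of Corollary \ref{param}]
By strict stability and the implicit function theorem, $S_H$ persists under small deformations of $M$. By uniqueness, the map is then continuous and equivariant. Both spaces are manifolds of dimension $6|\chi(\Sigma)|$, so by invariance of domain it suffices to prove injectivity.

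Suppose that two leaves have the same marked conformal class and the same $A_0$. Write their metrics as $e^{2u_1}g_0$ and $e^{2u_2}g_0$, with $g_0$ hyperbolic, and let $\pm\mu_0$ be the eigenvalues of $A_0$ with respect to $g_0$. The Gauss equation reads
\[
\Delta_{g_0}u_i+1=\sigma^2e^{2u_i}+\mu_0^2e^{-2u_i}.
\]
The right side is convex in $u_i$. Hence $L_1(u_2-u_1)\le0$, where $L_1$ is the Jacobi operator of the first leaf. Strict stability gives $u_2\le u_1$, and by symmetry $u_1=u_2$. The leaves have the same fundamental forms, so the two holonomy representations are conjugate.
\end{proof}

\begin{proof}[Proof of Corollary \ref{fiber}]
Suppose that $|H|>7/4$ everywhere, and lift the surface to the infinite cyclic cover $M\cong\Sigma\times\R$. After labelling the ends suitably, the lift bounds an admissible region $V_+$ with $H>2h$, for some $h\in(7/8,1)$. A far translate of a lift of a least area fiber (\cite{FHS83}) bounds an admissible region $V_-\subset\operatorname{int}V_+$ with $H=0$. Lemma \ref{exist} gives a stable $h$-region $W$. By Lemma \ref{product} and \eqref{convex}, the volume of $\{0<\dist(\cdot,W)<r\}$ grows exponentially in $r$. But an infinite cyclic cover of a closed manifold has linear volume growth.
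\end{proof}

%------------------------------------------------------
\section{Remarks on the General Case}\label{general}
We now drop the assumption that the curve is a limit set. The integrals in Theorem \ref{turn} are no longer available, but the results of \S\ref{infinity} still apply.

\begin{proof}[Proof of Theorem \ref{jordan}]
Take $H_1=2h_1$. By symmetry, it suffices to show that there is exactly one $h$-region for each $h\in(h_1,1)$, and that it is stable. The remaining assertions then follow from Lemma \ref{nehari}.

We first claim that an admissible region $V\subset\HH$ with $H>2h$ on $\p V$ contains a stable $h$-region. Let $\mathcal D$ be the union of the closed half-spaces $D$ whose ideal boundaries lie in $\Omega^-$. This set is connected. Each such $D$ lies in $V$. Indeed, $D\setminus V$ is relatively compact, and if it were nonempty, then $\p V$ would have $H\le0$ at a point of its closure farthest from $\p D$.

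Let $E_j$ minimize $\Per-2h\Vol$ among the subsets of $V$ which agree with $V$ outside the ball of radius $j$ about a fixed point. Then $D\subset E_j$ for each $D$ as above. Otherwise, adding the relatively compact set $D\setminus E_j$ would increase the volume without increasing the perimeter. The latter follows from the divergence theorem, applied to the unit field $\bar\nb\dist(\cdot,\p D)$, which has nonnegative divergence in $D$.

A subsequence of the $E_j$ converges to a minimizer $E$ with $\mathcal D\subset E\subset V$. By (d), the component of $E$ containing $\mathcal D$ is a stable $h$-region. This proves the claim.

Apply the claim to a convex region from \cite{RS94} with $k>h^2$. We obtain a stable $h$-region $W_h$, which is unique by Lemma \ref{compare}. Now let $W$ be any $h$-region. Lemma \ref{compare} gives $W\subset W_h$. For $h_1<h'<h$, the claim gives $W_{h'}\subset W$. By Lemma \ref{compare} again, $\sup_{W_h}\dist(\cdot,W_{h'})\to0$ as $h'\to h$. Since $W$ is closed, $W=W_h$.
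\end{proof}

\begin{remark}
By \eqref{convex}, a connected properly embedded stable surface in $\HH$ with $\sqrt{15}/2<|H|<2$ bounds a convex set, so it has genus zero. In this range, constructions by bridges at infinity, such as that of \cite{Cos17}, cannot yield stable surfaces of positive genus.
\end{remark}

Uniqueness does fail on a large interval of values of $H$, as one can see from the classical screw-invariant CMC surfaces. Let
\[
I(h)=\int_{-h}^1\frac{x\,dx}{\sqrt{(1-x^2)(x+h)}}=\sqrt2\,\bigl(2\mathbf E(k)-\mathbf K(k)\bigr),\qquad k^2=\frac{1+h}2,
\]
where $\mathbf K$ and $\mathbf E$ are the complete elliptic integrals. The function $I$ is strictly decreasing, and its zero is $h_*=0.652\ldots$

\begin{pro}\label{lower}
For each $h\in(0,h_*)$, there is a Jordan curve which has two distinct $h$-regions, both bounded by disks.
\end{pro}

\begin{proof}
Write the metric of $\HH$ as $dr^2+\cosh^2r\,ds^2+\sinh^2r\,d\theta^2$. Fix $c>0$, and put
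\[
p=\cosh2r,\qquad\varphi=\theta-cs\pmod{2\pi},\qquad N=\tfrac12(p+1)+\tfrac12c^2(p-1).
\]
For a region $\{|\varphi|\le\psi(p)\}$, the functional $\Per-2a\Vol$ per unit of $s$ is
\[
\int\Bigl(\sqrt{N/(p^2-1)+(p^2-1)\psi'^2}-a\psi\Bigr)dp .
\]
Let $|a|<1$ and $J>1$. The Euler--Lagrange equation has the solution
\[
\psi_{a,J}(p)=\int_{p_0}^p\frac{\sqrt N\,(J-ap)\,dp}{(p^2-1)\sqrt{p^2-1-(J-ap)^2}},
\]
where $p_0>1$ is the simple zero of the last radicand. The two branches $\varphi=\pm\psi_{a,J}$ join smoothly at $p_0$, and they form a disk of mean curvature $2a$. The substitution $p=J/(x+a)$ shows that, for fixed $c$ and as $J\to\infty$,
\[
\sup|\psi_{a,J}|\to0,\qquad \sqrt J\,\psi_{a,J}(\infty)\to\sqrt{(1+c^2)/2}\;I(a).
\]

The function $\psi_{-h,J}$ is increasing, and we fix $c$ so large that $\psi_{-h,2}(\infty)>\pi$. Then $\psi_{-h,J}(\infty)$ takes every value in $(0,\pi)$ as $J$ varies. The function $\psi_{h,J}$ first increases and then decreases, and $I(h)>0$. So we can fix a large $J$ such that $0<\psi_{h,J}<\pi$ on $(p_0,\infty]$. Put $\alpha=\psi_{h,J}(\infty)$, and choose $J'$ with $\psi_{-h,J'}(\infty)=\pi-\alpha$. The two sets
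\[
\{|\varphi|\le\psi_{h,J}(p)\}\qquad\text{and}\qquad\HH\setminus\{|\varphi-\pi|<\psi_{-h,J'}(p)\}
\]
are $h$-regions for the Jordan curve formed by the two logarithmic spirals $\varphi=\pm\alpha$ and their endpoints. Only the second one contains the axis $r=0$.
\end{proof}

Thus $H_1\ge2h_*=1.304\ldots$ It would be interesting to know whether $2h_*$ is the optimal constant in Theorems \ref{main} and \ref{jordan}.

%------------------------------------------------------
\section{Appendix}
We prove Proposition \ref{third}. After reparametrization, the surfaces move with velocity $f\nu$. A dot denotes the derivative in $s$. In an ambient space of curvature $-1$, the standard evolution equations (\cite{HP99}) are
\[
\dot g=2fA,\qquad \dot B=-\nb^2f+f(1-B^2).
\]
The trace of the second one is \eqref{first}.

Assume that $h'(0)=0$. From now on we work at $s=0$, where
\begin{equation}\label{jac}
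\Delta f=2(\sigma^2-\mu^2)f .
\end{equation}
Since $H$ is constant, $\Div A=\Div A_0=0$. The variation of the Laplacian on a fixed function $u$ is therefore
\begin{align*}
\dot\Delta u&=-\langle\dot g,\nb^2u\rangle-\langle\Div\dot g-\tfrac12d\tr\dot g,\,du\rangle\\
&=-2hf\Delta u-2f\langle A_0,\nb^2u\rangle-2A_0(\nb f,\nb u).
\end{align*}
Next, using $\tr B^3=2h^3+6h\mu^2$ and then \eqref{jac}, we have
\begin{align*}
\p_s|A|^2&=-2\langle A,\nb^2f\rangle+2f(\tr B-\tr B^3)\\
&=-2\langle A_0,\nb^2f\rangle-2h\Delta f+4h(\sigma^2-3\mu^2)f\\
&=-2\langle A_0,\nb^2f\rangle-8h\mu^2f .
\end{align*}
Combining the two formulas with \eqref{jac} gives
\[
\dot Lf=-\dot\Delta f-f\,\p_s|A|^2=4h(\sigma^2+\mu^2)f^2+4f\langle A_0,\nb^2f\rangle+2A_0(\nb f,\nb f).
\]

Differentiating \eqref{first} gives $\dot Lf+L\dot f=2h''$. Multiply by $f$ and integrate over $S$. The term with $\dot f$ vanishes, since $L$ is symmetric and $Lf=0$. Moreover, $\Div A_0=0$ implies
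\[
\int_Sf^2\langle A_0,\nb^2f\rangle=-2\int_SfA_0(\nb f,\nb f).
\]
We obtain
\[
2h''\int_Sf=\int_S4h(\sigma^2+\mu^2)f^3-6fA_0(\nb f,\nb f),
\]
which is \eqref{cubic}.

%------------------------------------------------------
\begin{thebibliography}{CMS23}

\bibitem[And83]{And83} M. T. Anderson, \emph{Complete minimal hypersurfaces in hyperbolic $n$-manifolds}, Comment. Math. Helv. \textbf{58} (1983).

\bibitem[BEQ15]{BEQ15} V. Bonini, J. M. Espinar and J. Qing, \emph{Hypersurfaces in hyperbolic space with support function}, Adv. Math. \textbf{280} (2015).

\bibitem[CMS23]{CMS23} D. Choudhury, F. Mazzoli and A. Seppi, \emph{Quasi-Fuchsian manifolds close to the Fuchsian locus are foliated by constant mean curvature surfaces}, arXiv:2204.05736.

\bibitem[Cos06]{Cos06} B. Coskunuzer, \emph{Minimizing constant mean curvature hypersurfaces in hyperbolic space}, Geom. Dedicata \textbf{118} (2006).

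\bibitem[Cos17]{Cos17} B. Coskunuzer, \emph{$H$-surfaces with arbitrary topology in hyperbolic $3$-space}, J. Geom. Anal. \textbf{27} (2017).

\bibitem[CR75]{CR75} M. G. Crandall and P. H. Rabinowitz, \emph{Some continuation and variational methods for positive solutions of nonlinear elliptic eigenvalue problems}, Arch. Rational Mech. Anal. \textbf{58} (1975).

\bibitem[CY75]{CY75} S. Y. Cheng and S.-T. Yau, \emph{Differential equations on Riemannian manifolds and their geometric applications}, Comm. Pure Appl. Math. \textbf{28} (1975).

\bibitem[Eps84]{Eps84} C. L. Epstein, \emph{Envelopes of horospheres and Weingarten surfaces in hyperbolic $3$-space}, preprint, Princeton University, 1984.

\bibitem[FHS83]{FHS83} M. Freedman, J. Hass and P. Scott, \emph{Least area incompressible surfaces in $3$-manifolds}, Invent. Math. \textbf{71} (1983).

\bibitem[FS80]{FS80} D. Fischer-Colbrie and R. Schoen, \emph{The structure of complete stable minimal surfaces in $3$-manifolds of nonnegative scalar curvature}, Comm. Pure Appl. Math. \textbf{33} (1980).

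\bibitem[GS00]{GS00} B. Guan and J. Spruck, \emph{Hypersurfaces of constant mean curvature in hyperbolic space with prescribed asymptotic boundary at infinity}, Amer. J. Math. \textbf{122} (2000).

\bibitem[HLS23]{HLS23} Z. Huang, B. Lowe and A. Seppi, \emph{Uniqueness and non-uniqueness for the asymptotic Plateau problem in hyperbolic space}, arXiv:2309.00599.

\bibitem[HLZ20]{HLZ20} Z. Huang, L. Lin and Z. Zhang, \emph{Mean curvature flow in Fuchsian manifolds}, Commun. Contemp. Math. \textbf{22} (2020).

\bibitem[HLZ23]{HLZ23} Z. Huang, L. Lin and Z. Zhang, \emph{Modified mean curvature flow and CMC foliation conjecture in almost Fuchsian manifolds}, arXiv:2311.04298.

\bibitem[HP99]{HP99} G. Huisken and A. Polden, \emph{Geometric evolution equations for hypersurfaces}, Lecture Notes in Math. \textbf{1713}, Springer, 1999.

\bibitem[HW13]{HW13} Z. Huang and B. Wang, \emph{On almost-Fuchsian manifolds}, Trans. Amer. Math. Soc. \textbf{365} (2013).

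\bibitem[HW15]{HW15} Z. Huang and B. Wang, \emph{Counting minimal surfaces in quasi-Fuchsian three-manifolds}, Trans. Amer. Math. Soc. \textbf{367} (2015).

\bibitem[KS08]{KS08} K. Krasnov and J.-M. Schlenker, \emph{On the renormalized volume of hyperbolic $3$-manifolds}, Comm. Math. Phys. \textbf{279} (2008).

\bibitem[Lab91]{Lab91} F. Labourie, \emph{Probl\`eme de Minkowski et surfaces \`a courbure constante dans les vari\'et\'es hyperboliques}, Bull. Soc. Math. France \textbf{119} (1991).

\bibitem[Law70]{Law70} H. B. Lawson, \emph{Complete minimal surfaces in $S^3$}, Ann. of Math. \textbf{92} (1970).

\bibitem[Mag12]{Mag12} F. Maggi, \emph{Sets of finite perimeter and geometric variational problems}, Cambridge University Press, 2012.

\bibitem[Mor03]{Mor03} F. Morgan, \emph{Regularity of isoperimetric hypersurfaces in Riemannian manifolds}, Trans. Amer. Math. Soc. \textbf{355} (2003).

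\bibitem[MP11]{MP11} R. Mazzeo and F. Pacard, \emph{Constant curvature foliations in asymptotically hyperbolic spaces}, Rev. Mat. Iberoam. \textbf{27} (2011).

\bibitem[Neh49]{Neh49} Z. Nehari, \emph{The Schwarzian derivative and schlicht functions}, Bull. Amer. Math. Soc. \textbf{55} (1949).

\bibitem[Qui20]{Qui20} K. Quinn, \emph{Asymptotically Poincar\'e surfaces in quasi-Fuchsian manifolds}, Proc. Amer. Math. Soc. \textbf{148} (2020).

\bibitem[RS94]{RS94} H. Rosenberg and J. Spruck, \emph{On the existence of convex hypersurfaces of constant Gauss curvature in hyperbolic space}, J. Differential Geom. \textbf{40} (1994).

\bibitem[RST10]{RST10} H. Rosenberg, R. Souam and E. Toubiana, \emph{General curvature estimates for stable $H$-surfaces in $3$-manifolds and applications}, J. Differential Geom. \textbf{84} (2010).

\bibitem[Ton96]{Ton96} Y. Tonegawa, \emph{Existence and regularity of constant mean curvature hypersurfaces in hyperbolic space}, Math. Z. \textbf{221} (1996).

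\bibitem[Uhl83]{Uhl83} K. K. Uhlenbeck, \emph{Closed minimal surfaces in hyperbolic $3$-manifolds}, Seminar on minimal submanifolds, Ann. of Math. Stud. \textbf{103}, Princeton University Press, 1983.

\bibitem[Yau73]{Yau73} S.-T. Yau, \emph{Remarks on conformal transformations}, J. Differential Geom. \textbf{8} (1973).

\end{thebibliography}
\end{document}
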